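\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\MV}{\mathrm{MV}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\leqd}{\overset{d}{\le}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\arccosh}{arccosh}

\title{Randomized Low-Rank Approximation:\\ Exact Error Laws and the Optimal Number of Matrix-Vector Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Witten and Cand\`es found the exact worst-case error of the randomized range finder and asked whether their bound for its powered version is tight. We give the exact worst-case distribution for every number of power steps. We then determine the limits of all adaptive algorithms. For every dimension $n$, rank $k<n$ and accuracy $\epsilon>0$, the number of matrix-vector products needed for a rank-$k$ approximation with spectral error $(1+\epsilon)\sigma_{k+1}$ is of order $\min\{n,k+N_\star\}$, where $N_\star=k\log(n/k)/(2\arccosh(1+\epsilon))$. When $k$ and $N_\star$ are $o(n)$, it equals $(1+o(1))N_\star+O(k)$. Block Krylov iteration is thus optimal down to the leading constant.
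\end{abstract}

\section{Introduction}

The standard way to compress a large matrix is to apply it to a few random vectors and to project onto the span of the results. When the singular values decay slowly, one multiplies several more times. Products with the matrix usually dominate the cost, so the basic question is how much accuracy a given number of them can buy. Witten and Cand\`es \cite{WC} answered this exactly for the simplest scheme. Here we answer it for the iterated scheme, and then for arbitrary algorithms.

\subsection{Low-rank approximation from matrix-vector products}

Let $A$ be a real $m\times n$ matrix, $m\ge n$, with singular values $\sigma_1\ge\sigma_2\ge\cdots$. Its distance in the spectral norm from the matrices of rank $k$ is $\sigma_{k+1}$. Algorithm \ref{alg} tries to come close to this benchmark using $\ell=k+p<n$ random vectors and $(2q+2)\ell$ products with $A$ or $A^*$; see \cite{RST,HMT,MM,TW}.

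\begin{algorithm}[h]
\caption{Randomized range finder with $q$ iterations}
\label{alg}
\begin{algorithmic}[1]
\State Draw $G\in\R^{n\times\ell}$ with i.i.d.\ $\mathcal N(0,1)$ entries.
\State \emph{Power version:} $K=(AA^*)^qAG$. \quad \emph{Krylov version:} $K=[AG,\ (AA^*)AG,\ \ldots,\ (AA^*)^qAG]$.
\State Find an orthonormal basis $Q$ of the range of $K$ and \textbf{return} $QQ^*A$.
\end{algorithmic}
\end{algorithm}

For $q=0$ the worst case is described by a single random variable. Let $X_1$ and $X_2$ be Gaussian matrices of sizes $(n-k)\times k$ and $(n-k)\times p$, and let the diagonal matrix $\Sigma$ hold the singular values of a $(k+p)\times k$ Gaussian matrix, the three being independent. Put
\begin{equation}\label{eq:W}
W=\bigl\|(I-X_2X_2^\dagger)\begin{bmatrix}X_1\Sigma^{-1}&I_{n-k}\end{bmatrix}\bigr\|.
\end{equation}
When $k$ and $p$ are large and $\ell\ll n$, $W$ is close to $\sqrt n/(\sqrt{k+p}-\sqrt k)$. We write $\leqd$ for stochastic order.

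\begin{theorem}[\cite{WC}]\label{thm:WC}
If $q=0$, then $\|(I-QQ^*)A\|\leqd\sigma_{k+1}W$ for every $A$, and $W$ cannot be replaced by a stochastically smaller variable.
\end{theorem}

Witten and Cand\`es deduced the bound $\sigma_{k+1}W^{1/(2q+1)}$ for the power version and left its tightness open. They also showed that for $q=0$ no other distribution of $G$ does better. Epperly and Webber \cite{EW} recently obtained the Frobenius-norm counterparts, again for $q=0$. For $q\ge1$, Tropp and Webber \cite{TW} give explicit upper bounds for both versions.

Once several rounds of products are allowed, the natural competitors include every algorithm that chooses its next vector in the light of the previous answers. Let $\MV(n,k,\epsilon)$ be the least $N$ for which a randomized algorithm, using at most $N$ adaptively chosen products $Av$ or $A^*v$, returns a matrix $\hat A$ of rank at most $k$ with
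\begin{equation}\label{eq:goal}
\|A-\hat A\|\le(1+\epsilon)\,\sigma_{k+1}
\end{equation}
with probability at least $2/3$ on every input. (All bounds below are uniform in $m\ge n$.) For small $\epsilon$, Musco and Musco \cite{MM} proved $\MV=O(k\log n/\sqrt\epsilon)$. Bakshi and Narayanan \cite{BN} proved a lower bound of the same order for $k=1$ and $n$ at least polynomial in $1/\epsilon$. They asked for the joint dependence on $k$, $\log n$ and $\epsilon$. The best lower bound we know for general $k$ is $\Omega(\min\{n,k/\sqrt\epsilon\})$, due to Zhang et al.\ \cite{Zh}; it has no logarithm. These two lower bounds concern approximations obtained by projecting $A$. For the related problem of finding the top $k$ eigenvectors, Simchowitz, El Alaoui and Recht \cite{SAR} proved a lower bound of order $k\log n/\sqrt{\mathrm{gap}}$ when $n$ exceeds a polynomial in $k$ and $1/\mathrm{gap}$.

\subsection{Sharp bounds}

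Our first result extends Theorem \ref{thm:WC} to every $q$, with the same variable $W$.

\begin{theorem}[{\bf Error laws}]\label{thm:laws}
Let $q\ge1$ and $r=2q+1$, and put $\psi_r(\theta)=\frac{r^r}{(r-1)^{r-1}}\,\theta^{2r-2}(\theta^2-1)$. For the power version and every $\theta>1$,
\begin{equation}\label{eq:power}
\max_A\ \P\bigl(\|(I-QQ^*)A\|>\theta\,\sigma_{k+1}\bigr)=\P\bigl(W^2>1+\psi_r(\theta)\bigr).
\end{equation}
The maximum is attained when $\sigma_1=\cdots=\sigma_k=\theta\sqrt{r/(r-1)}$ and $\sigma_{k+1}=\cdots=\sigma_n=1$. For the Krylov version and every $A$,
\begin{equation}\label{eq:krylov}
\|(I-QQ^*)A\|\leqd\sigma_{k+1}\cosh\Bigl(\frac{\arccosh W}{r}\Bigr).
\end{equation}
\end{theorem}

Thus $\psi_r^{-1}(W^2-1)$ is the least stochastic upper bound on the relative error of the power version. It is strictly smaller than $W^{1/r}$, and for large $W$ it is asymptotic to $((r-1)^{r-1}/r^r)^{1/(2r)}\,W^{1/r}$. This settles the question in \cite{WC}: the exponent there is correct, but the constant is not. In the example of \cite{WC}, with $n=10^9$, $k=p=200$, $q=3$ and $W\approx5400$, their bound gives $3.41$, whereas \eqref{eq:power} gives $2.81$ and \eqref{eq:krylov} gives $2.02$.

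If $\ell\approx k$ and $\log W\approx\frac12\log(n/k)$, the factor in \eqref{eq:krylov} reaches $1+\epsilon$ after about
\[
N_\star=\frac{k\log(n/k)}{2\arccosh(1+\epsilon)}
\]
products. Our main result is that no algorithm does better.

\begin{theorem}[{\bf Optimal number of products}]\label{thm:main}
There are absolute constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item[(i)] For all $1\le k<n$ and all $\epsilon>0$,
\[
c\min\{n,\,k+N_\star\}\le\MV(n,k,\epsilon)\le C\min\{n,\,k+N_\star\}.
\]
\item[(ii)] For every $\gamma\in(0,1/3)$ there is $\delta>0$ such that, whenever $k\le\delta n$ and $N_\star\le\delta n$,
\[
(1-\gamma)N_\star\le\MV(n,k,\epsilon)\le(1+\gamma)N_\star+Ck.
\]
The Krylov version of Algorithm \ref{alg}, truncated to rank $k$, attains the upper bound with success probability at least $1-\gamma$. Conversely, there is a random input on which every algorithm using at most $(1-\gamma)N_\star$ products violates \eqref{eq:goal} with probability at least $1-\gamma$, even if it may return a matrix of rank up to $\delta n$.
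\end{enumerate}
\end{theorem}

For $\epsilon\le1$ and $k\le n/2$, part (i) reads
\[
\MV(n,k,\epsilon)\asymp\min\Bigl\{n,\ \frac{k\log(n/k)}{\sqrt\epsilon}\Bigr\},
\]
which answers the question in \cite{BN}. To our knowledge the sharp lower bound in part (ii) is new even for $k=1$.

\subsection{Innovations}

The upper bounds use polynomial filters, as in \cite{MM,TW}. The Krylov bound of \cite{TW} already has the right constant in front of its logarithm. That bound adapts to decaying spectra, but in the worst case it involves $kn/p$ where \eqref{eq:krylov} has $W^2$. Most of our work goes into the lower bound.

As in \cite{Zh}, we hide a $k$-dimensional kernel in a random positive semidefinite matrix, and we rely on the conditioning property of Wishart matrices found in \cite{BHSW}. From \cite{SAR} we take the idea of tracking a $k\times k$ determinant that each query can increase only by a small factor. Three ingredients are added here.

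First, our matrix is the \emph{inverse} of a Wishart-type matrix. Most of its eigenvalues then lie close to the kernel, and a query in a fresh direction reveals very little. Second, an overlap inequality with an asymptotically sharp constant controls the determinant, even after the algorithm has found part of the kernel. Third, an inverse Wishart matrix has few large eigenvalues, and for very small $\epsilon$ the algorithm exhausts them. We supply more by tilting the density with a power of a determinant. The power is chosen so that $N$ queries cancel the tilt exactly, and the total progress of any algorithm then reduces to a trace computation. This is what gives the whole range of $\epsilon$.

\subsection{Notation}

We write $|x|$ for the Euclidean norm, $\preceq$ for the semidefinite order, and $T_r$ for the Chebyshev polynomial of degree $r$. A frame is a matrix with orthonormal columns. The symbols $\spn(Y,U)$ and $(Y,U)^\perp$ denote the span of the columns of the listed matrices and its orthogonal complement. Operators on a subspace are extended by zero, while their determinants and inverses are taken on the subspace. Throughout,
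\[
L=\log(n/k),\qquad \alpha=\arccosh(1+\epsilon),\qquad d=n-k,
\]
so that $N_\star=kL/(2\alpha)$.

\section{Proofs}

\subsection{Overlap}

Given what the algorithm has seen, the hidden frame $U$ will have a density proportional to $\exp(\frac12\tr U^*HU)$. The key fact is that such a frame can be correlated with a known vector only to the extent that $U^*HU$ is already large.

\begin{lemma}[{\bf Overlap}]\label{lem:overlap}
Let $0<\eta\le1/50$ and $H\succeq0$. Let $\cL,\cS\subset\R^n$ be subspaces with $\dim\cL\ge n_0+k$ and $\dim\cS\le j$. Let $U$ be a random $k$-frame in $\cL$ whose density with respect to the uniform measure is proportional to $\exp(\frac12\tr U^*HU)$. Put $\Pi=I-UU^*$ and $B=U^*HU+\Delta I_k$, where $\Delta\ge4(k+j)\log(3/\eta)$. Then with probability at least $1-e^{-\Delta/4}$,
\begin{equation}\label{eq:overlap}
\lmin(B)\le\eta^3n_0\quad\Longrightarrow\quad|B^{-1/2}U^*s|^2\le\frac{|\Pi s|^2}{(1-3\eta)n_0}\quad\text{for all }s\in\cS.
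\end{equation}
\end{lemma}

The remaining subsections are arranged as follows.
\begin{itemize}
\item Section \ref{sec:overlap} proves the overlap lemma.
\item Sections \ref{sec:laws} and \ref{sec:upper} prove Theorem \ref{thm:laws} and the upper bound in Theorem \ref{thm:main}. They do not use the lemma.
\item Sections \ref{sec:hard} and \ref{sec:step} construct the hard matrices and study the effect of one query.
\item Section \ref{sec:lower} completes the proof of Theorem \ref{thm:main}.
\end{itemize}
Standard facts about Gaussian matrices are collected in the Appendix.

\subsection{Proof of the overlap lemma}\label{sec:overlap}

We test $U$ along a random direction adapted to $B$. Draw $g$ uniformly from the unit sphere of $\R^k$, independently of $U$, and set
\[
e=\frac{B^{-1/2}g}{|B^{-1/2}g|},\qquad u=Ue,\qquad b=e^*Be=u^*Hu+\Delta .
\]
Complete $e$ to an orthogonal matrix $[e\ E]$ and put $U'=UE$. Given $U$, the vector $e$ has density $\det(B)^{1/2}b^{-k/2}$ on the sphere. Also $\det B=b'\det(U'^*HU'+\Delta I)$, where $b'=1/(e^*B^{-1}e)\in[\Delta,b]$. Hence, given $U'$, the density of $u$ on the unit sphere of $\cL'=\cL\cap(U')^\perp$ is proportional to
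\[
\omega(u)=\exp\bigl((b-\Delta)/2\bigr)\,(b'/\Delta)^{1/2}\,(b/\Delta)^{-k/2}.
\]
Since $\Delta\ge k$, we have $1\le\omega(u)\le\exp((b-\Delta)/2)$. So the normalized density is also at most $\exp((b-\Delta)/2)$.

Let $P$ be the orthogonal projector onto the projection of $\cS$ on $\cL'$. Call $(U,g)$ \emph{bad} if $(1-\eta)n_0|Pu|^2>b$. With $\E_0$ the expectation over a uniform unit vector of $\cL'$,
\begin{equation}\label{eq:bad}
\P(\text{bad}\mid U')\le e^{-\Delta/2}\,\E_0\exp\bigl(\tfrac12(1-\eta)n_0|Pu|^2\bigr)\le e^{-\Delta/2}\eta^{-j/2}.
\end{equation}
For the last step, write $u$ as the direction of a standard Gaussian vector $x\in\cL'$. Then $\E[\,|Px|^2\mid u]\ge n_0|Pu|^2$, and Jensen's inequality reduces the bound to the moment generating function of a chi-square variable.

Now fix a $U$ for which \eqref{eq:overlap} fails at some $s$. Let $g_0$ be the unit vector along $B^{-1/2}U^*s$. Let $g_1$ be a unit eigenvector of $B$ for $\lmin(B)$ with $g_0^*g_1\ge0$. Consider any unit $g$ within distance $\eta$ of $(g_0+3\eta g_1)/|g_0+3\eta g_1|$. It satisfies $g^*g_1\ge\eta$ and $|g-g_0|\le7\eta$, and therefore
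\[
b=|B^{-1/2}g|^{-2}\le\frac{\lmin(B)}{\eta^2}\le\eta n_0,\qquad
\frac{(u^*s)^2}{b}=(g^*B^{-1/2}U^*s)^2\ge(1-\eta)|B^{-1/2}U^*s|^2 .
\]
The projection of $s$ on $\cL'$ has squared length at most $|\Pi s|^2+(u^*s)^2$, so $|Pu|^2\ge(u^*s)^2/(|\Pi s|^2+(u^*s)^2)$. If $(U,g)$ were not bad, we would obtain
\[
|\Pi s|^2\ge\bigl((1-\eta)n_0-b\bigr)\frac{(u^*s)^2}{b}\ge(1-3\eta)n_0|B^{-1/2}U^*s|^2,
\]
contrary to the choice of $s$. Thus $(U,g)$ is bad for all $g$ in a cap of radius $\eta$. Such a cap has measure at least $(\eta/3)^k$, because $(3/\eta)^k$ of them cover the sphere. By \eqref{eq:bad}, the probability that \eqref{eq:overlap} fails is at most $(3/\eta)^{k+j}e^{-\Delta/2}\le e^{-\Delta/4}$. \qed

\subsection{Proof of Theorem \ref{thm:laws}}\label{sec:laws}

By rotational invariance and scaling we may take $A=\diag(\sigma_1,\ldots,\sigma_n)$ with $\sigma_{k+1}\le1$. (If $\sigma_{k+1}=0$, the bounds apply to every multiple of $A$ and give error zero.) Split vectors as $y=(y_1,y_2)\in\R^k\times\R^{n-k}$, and split the rows of $G$ into $G_1$ and $G_2$ accordingly. Define
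\[
\tau=\max\{|y_1|/|y_2|:\ G^*y=0,\ y\ne0\}.
\]
Following \cite{WC}, take an SVD $G_1=O_1[\Sigma\ \ 0]O_2^*$ and write $G_2O_2=[X_1\ X_2]$. The equation $G^*y=0$ says that $X_2^*y_2=0$ and $O_1^*y_1=-\Sigma^{-1}X_1^*y_2$. Hence $\tau=\|(I-X_2X_2^\dagger)X_1\Sigma^{-1}\|$, and \eqref{eq:W} gives $W^2=1+\tau^2$.

Let $\phi$ be a polynomial such that the range of $\phi(A)G$ lies in that of $Q$. Suppose that $a,b>0$ satisfy
\begin{equation}\label{eq:filter}
\sigma^2-\theta^2\le a\,\phi(\sigma)^2\quad(\sigma\ge0),\qquad
\sigma^2-\theta^2\le-b\,\phi(\sigma)^2\quad(0\le\sigma\le1).
\end{equation}
If $Q^*x=0$, then $y=\phi(A)x$ obeys $G^*y=0$, and so
\begin{equation}\label{eq:quad}
|Ax|^2-\theta^2|x|^2\le a|y_1|^2-b|y_2|^2\le(a\tau^2-b)|y_2|^2 .
\end{equation}
Consequently $\|(I-QQ^*)A\|\le\theta$ whenever $W^2\le1+b/a$.

For the power version take $\phi(\sigma)=\sigma^r$, $b=\theta^2-1$ and $a=\max_\sigma(\sigma^2-\theta^2)\sigma^{-2r}$. The maximum occurs at $\sigma^2=r\theta^2/(r-1)$, which gives $b/a=\psi_r(\theta)$. For the two-level matrix in the theorem, the first inequality in \eqref{eq:quad} is an equality, and $y$ ranges over the whole kernel of $G^*$. Its error therefore exceeds $\theta$ exactly when $\tau^2>b/a$. This proves \eqref{eq:power}.

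For the Krylov version take $\phi=T_r$ and $b=\theta^2-1$. The function $x\mapsto T_r(\sqrt x)^2=\frac12(1+T_r(2x-1))$ is convex on $[1,\infty)$. So for $\sigma>\theta$,
\[
\frac{T_r(\sigma)^2}{\sigma^2-\theta^2}\ge\frac{T_r(\sigma)^2-T_r(\theta)^2}{\sigma^2-\theta^2}\ge\frac{T_r(\theta)^2-1}{\theta^2-1}.
\]
Thus \eqref{eq:filter} holds with $b/a=T_r(\theta)^2-1$. The error is at most $\theta$ whenever $W\le T_r(\theta)$, which is \eqref{eq:krylov}. \qed

\subsection{Proof of the upper bound in Theorem \ref{thm:main}}\label{sec:upper}

We must show that truncation to rank $k$ does not affect the leading constant. Keep the notation of Section \ref{sec:laws}.

\begin{lemma}\label{lem:trunc}
Let $\beta>0$, $s=\sinh\beta$ and $h=\lceil1/s\rceil$, and let $j\ge3+3/\beta$ be an odd integer. Run the Krylov version with $2q+1=j+2(h-1)$, and let $\hat A$ be the rank-$k$ truncated SVD of $QQ^*A$. Then
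\[
\|A-\hat A\|^2\le1+(1+9\zeta^2)s^2,\qquad\text{where }\zeta=2e^{-j\beta}\|G_2G_1^\dagger\|.
\]
\end{lemma}

\begin{proof}
The polynomial $\phi=T_j\cdot(T_h'/h^2)^2$ is odd and has degree $2q+1$. On $[0,1]$ it satisfies $|\phi(\sigma)|\le1$ and $(1-\sigma^2)|\phi(\sigma)|\le h^{-2}\le s^2$. For $\sigma=\cosh x$ with $x\ge\beta$, the inequality $(\log\sinh x)'\le1+1/\beta$ gives
\[
\phi(\sigma)\ge\tfrac12e^{jx}\ge\tfrac12e^{j\beta}(\sigma^2-1)^{3/2}/s^3 .
\]
Let $E$ consist of the coordinate vectors $e_i$ with $\sigma_i>\cosh\beta$, and let $S=\diag(\sigma_i^2-1)\succeq s^2I$ over the same indices. Put $J=I-A^2$. The vectors $\phi(A)GG_1^\dagger e_i/\phi(\sigma_i)$, with $e_i$ read as an element of $\R^k$, lie in the range of $Q$. They form a matrix $E+F$ in which $F$ is supported on the last $n-k$ rows. The bounds on $\phi$ yield
\[
\|FS^{1/2}\|\le\zeta s,\qquad\|FS^{3/2}\|\le\zeta s^3,\qquad\|JFS^{1/2}\|\le\zeta s^3 .
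\]

Write $\hat A=XX^*A$, where $X$ holds the top $k$ Ritz vectors of $A^2$ in the range of $Q$, and let $Y$ hold the remaining Ritz vectors, if any. Then $Y^*JX=0$, and $J_1=Y^*JY\succeq0$ by interlacing. Since $JE=-ES$, the matrix $\Xi=Y^*(E+F)S^{1/2}$ solves
\[
J_1\Xi+\Xi S=\Gamma,\qquad\Gamma=Y^*(JF+FS)S^{1/2}.
\]
Hence $\Xi=\int_0^\infty e^{-xJ_1}\Gamma e^{-xS}\,dx$ has norm at most $\|\Gamma\|/s^2\le2\zeta s$. A unit vector $y$ orthogonal to $X$ satisfies $S^{1/2}E^*y=\Xi^*Y^*y-S^{1/2}F^*y$, so $|S^{1/2}E^*y|\le3\zeta s$. The claim follows from $A^2\preceq(1+s^2)I+ESE^*$.
\end{proof}

Fix a small $\eta>0$ and take $p=\lfloor\eta k\rfloor$ and $\beta=(1-\eta)\alpha$. If $n/k$ is large, Lemma \ref{lem:gauss} gives $\|G_2G_1^\dagger\|\le12\eta^{-2}e^{L/2}$ with probability at least $1-2\eta$. We then have $9\zeta^2\le\eta$ for an admissible $j\le5+(L/2+C_\eta)/\beta$, where $C_\eta$ depends only on $\eta$. Since $s\le(1-\eta)\sinh\alpha$, the lemma gives $\|A-\hat A\|\le\cosh\alpha=1+\epsilon$. As $h-1\le1/\beta$, the number of products is
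\begin{equation}\label{eq:upper}
(2q+2)\ell\le(1+\eta)k\Bigl(6+\frac{L/2+C_\eta+2}{(1-\eta)\alpha}\Bigr)\le(1+\gamma)N_\star+12k,
\end{equation}
provided that $\eta$, and then $k/n$, are small enough in terms of $\gamma$. No restriction on $N_\star$ was used.

\subsection{The hard matrices}\label{sec:hard}

We turn to the lower bound in Theorem \ref{thm:main}(ii). Fix $\eta\le1/50$, small in terms of $\gamma$, and then take $\delta$ small in terms of $\eta$. ``With high probability'' means with probability tending to one as $\delta\to0$, uniformly in $n$, $k$, $\epsilon$ and the algorithm. Note that $n$ and $L$ tend to infinity in this limit. Set
\[
N=\lfloor(1-\gamma)N_\star\rfloor,\qquad n_0=n-2N-k .
\]

Draw a uniform $k$-frame $U$ in $\R^n$ and put $\Pi=I-UU^*$. Given $U$, draw a positive definite operator $Z$ on $U^\perp$ with density
\begin{equation}\label{eq:prior}
f(Z)\propto\det(Z)^{a}\,\det(\mu\Pi+Z)^{-\kappa}\,e^{-\tr Z/2}.
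\end{equation}
Let $R=\mu\Pi+Z$ and $M=R^\dagger$, so that $U$ spans the kernel of $M$. Take $\delta_0$ from Lemma \ref{lem:edge} and put $\epsilon_0=\min(\eta,\delta_0/3)$. The parameters, and two numbers $\rho_-<\rho_+$, are as follows.
\begin{itemize}
\item \emph{Model I, for $\epsilon>\epsilon_0$.} Take $\mu=\kappa=0$ and $a=(\nu-d-1)/2$, where $\nu=\lceil d\,e^{2(1+2\eta)\alpha}\rceil$. Thus $Z$ is Wishart with $\nu$ degrees of freedom. Put $\rho_\pm=(\sqrt\nu\pm e^{\eta\alpha}\sqrt d)^2$.
\item \emph{Model II, for $\epsilon\le\epsilon_0$.} Take $a=0$, $\kappa=N$ and $\mu=2(1+\eta)^2\epsilon n$. Put $\rho_-=\mu$ and $\rho_+=\mu+4(1+\eta)n$.
\end{itemize}
The input, padded with zero rows if $m>n$, is the symmetric matrix
\begin{equation}\label{eq:input}
A=\lambda I-(\lambda-1)\rho_+M,\qquad\lambda=\frac{\rho_++\rho_-}{\rho_+-\rho_-}\ \ge\ 1+(1+\eta)\epsilon .
\end{equation}
The last inequality is an equality in Model II. In Model I it follows from $\lambda\ge\cosh((1+\eta)\alpha)$ and convexity. If the spectrum of $R$ on $U^\perp$ lies in $[\rho_-,\rho_+]$, then that of $A$ on $U^\perp$ lies in $[-1,1]$, and $\sigma_{k+1}(A)\le1$.

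A product with $A$ or $A^*$ is equivalent to a product with $M$. By conditioning on its internal randomness and adding queries, we may assume that the algorithm is deterministic and makes exactly $N$ linearly independent queries. After $t$ of them, let $V\in\R^{n\times t}$ hold the queries, let $Y=MV$ hold the answers, and let $\cF_t$ be the information in $(V,Y)$. Then $U^*Y=0$ and $RY=\Pi V$. With $F=V-\mu Y$, the algorithm knows the matrices
\[
H_t=F(Y^*F)^{-1}F^*,\qquad D_t=\mu I+H_t-V(Y^*V)^{-1}V^* .
\]
They are unchanged if the queries are replaced by another basis of their span. We have $H_t\succeq0$, because $Y^*F=Y^*ZY$, and we have $D_tY=0$. The Schur complements of $Z$ and $R$ with respect to $\spn(Y)$ are
\begin{equation}\label{eq:schur}
Z_t=Z-\Pi H_t\Pi,\qquad R_t=R-\Pi V(Y^*V)^{-1}V^*\Pi=\Pi D_t\Pi+Z_t .
\end{equation}
Both are positive definite on the $(d-t)$-dimensional space $(Y,U)^\perp$, and $R_t^{-1}$ is the compression of $M$ to this space.

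For the analysis only, we introduce an auxiliary matrix $\Phi_t$. In Model I it is empty. In Model II it has $2(N-t)$ columns which, given $(U,Z)$, are independent $\mathcal N(0,R_t^{-1})$ vectors in $(Y,U)^\perp$.

\begin{lemma}[{\bf Conditional law}]\label{lem:post}
Let $0\le t\le N$. Given $(\cF_t,\Phi_t)$, the frame $U$ has the law in Lemma \ref{lem:overlap} with $H=H_t$ and $\cL=(Y,\Phi_t)^\perp$, and $\dim\cL\ge n_0+k$. Given also $U$, the operator $Z_t$ is Wishart on $(Y,U)^\perp$. In Model I it has $\nu+t$ degrees of freedom and identity covariance. In Model II it has $d-t+1$ degrees of freedom and covariance $(I+\Phi_t\Phi_t^*)^{-1}$.
\end{lemma}

\begin{proof}
Consider the image of Lebesgue measure on $\R^{n\times d}$ under $X\mapsto M=XX^*$. By the formula for the Wishart density, the kernel of $M$ is uniform, and the restriction of $M$ to its range carries the weight $\det^{(k-1)/2}$. Inversion of symmetric $d\times d$ matrices has Jacobian $\det(R)^{-d-1}$. In the coordinates $(U,R)$ the image measure is therefore proportional to
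\begin{equation}\label{eq:leb}
\det(R)^{-(k-1)/2-d-1}\,dU\,dR,
\end{equation}
with $dU$ uniform. Relative to this measure, our matrix $M$ has density $g(M)=f(Z)\det(R)^{(k-1)/2+d+1}$, while a Gaussian $X$ gives the density $e^{-\tr M/2}$, both up to constants.

For Gaussian $X$, Lemma \ref{lem:adaptive} gives $M=Y(Y^*V)^{-1}Y^*+X'X'^*$, where $X'$ has $d-t$ columns that are conditionally standard Gaussian in $V^\perp$. The difference $\tr M-\tr X'X'^*$ is known from $\cF_t$. By Bayes' rule, under our law $M$ has the same representation, with $X'$ having a Lebesgue density proportional to $g(M)$.

Orthogonal projection maps $V^\perp$ bijectively onto $Y^\perp$, since $V^*Y$ is invertible. Let $X''$ be the image of $X'$; this change of variables has a constant Jacobian. The matrix $X''X''^*$ is the compression of $M$ to $Y^\perp$. Its kernel in $Y^\perp$ is spanned by $U$, and its pseudo-inverse is $R_t$. Now apply \eqref{eq:leb} in $Y^\perp$, with $d-t$ in place of $d$, and use
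\[
\det R=\det(R_t)\,\frac{\det(Y^*V)}{\det(Y^*Y)},\qquad\det Z=\det(Z_t)\,\frac{\det(Y^*F)}{\det(Y^*Y)} .
\]
We find that $(U,R_t)$ has conditional density proportional to $f(Z)\det(R_t)^t$. For fixed $U$, the map $R_t\mapsto Z_t$ is a translation, and $Z\succ0$ if and only if $Z_t\succ0$. Also $\tr Z=\tr H_t-\tr U^*H_tU+\tr Z_t$. So, given $\cF_t$, the pair $(U,Z_t)$ has density proportional to
\begin{equation}\label{eq:post}
\exp\bigl(\tfrac12\tr U^*H_tU\bigr)\,\det(Z_t)^a\,\det(R_t)^{t-\kappa}\,e^{-\tr Z_t/2}
\end{equation}
on frames $U$ in $Y^\perp$ and positive definite $Z_t$.

In Model I we have $R_t=Z_t$, and the lemma follows. In Model II, the density of $\Phi_t$ is proportional to $\det(R_t)^{N-t}\exp(-\frac12\tr\Phi_t^*R_t\Phi_t)$, which cancels the determinant in \eqref{eq:post}. The joint density of $(U,\Phi_t,Z_t)$ is thus proportional to
\[
\exp\bigl(\tfrac12\tr U^*H_tU\bigr)\,\exp\bigl(-\tfrac12\tr\Phi_t^*D_t\Phi_t\bigr)\,\exp\bigl(-\tfrac12\tr(I+\Phi_t\Phi_t^*)Z_t\bigr).
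\]
The last factor is the stated Wishart density. Its integral over $Z_t$ is a constant times a power of $\det(I+\Phi_t^*\Phi_t)$, so it does not depend on $U$. The base measure on pairs $(U,\Phi_t)$ with $U^*\Phi_t=0$ is invariant under the orthogonal group of $Y^\perp$. Under that measure, $U$ given $\Phi_t$ is therefore uniform in $(Y,\Phi_t)^\perp$. This space has dimension at least $n-2N=n_0+k$.
\end{proof}

Take $t=0$ in the lemma. In Model II the covariance is at most the identity, so $\|Z\|\le4(1+\eta)n$ with high probability by Lemma \ref{lem:gauss}. In Model I, Lemma \ref{lem:gauss} places the spectrum of $Z$ in $[\rho_-,\rho_+]$. Hence in both models
\begin{equation}\label{eq:tail}
\sigma_{k+1}(A)\le1\quad\text{with high probability.}
\end{equation}

\subsection{The effect of one query}\label{sec:step}

In this section $V$ and $Y$ refer to time $t-1$, and $v$ is the $t$th query. After subtracting a combination of earlier queries we may assume that $Y^*v=0$. The answer $y=Mv$ then satisfies $V^*y=0$. Block elimination gives
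\begin{equation}\label{eq:update}
H_t=H_{t-1}+z_tz_t^*,\qquad z_t=\frac{w}{\sqrt{y^*w}},\qquad w=v-\mu y-H_{t-1}y=v-D_{t-1}y .
\end{equation}
From $Zy=\Pi(v-\mu y)$ and \eqref{eq:schur} we get
\begin{equation}\label{eq:telescope}
\Pi w=Z_{t-1}y,\qquad|\Pi z_t|^2=\tr Z_{t-1}-\tr Z_t .
\end{equation}
The quantity $|\Pi z_t|^2/n_0$ will bound the progress made by the query.

In Model I we have $D_{t-1}=0$, so $z_t$ is a multiple of $v$ and $|\Pi z_t|^2=|\Pi v|^2/(v^*Z_{t-1}^{-1}v)$. By Lemma \ref{lem:post}, this is a chi-square variable with $\nu-d+2t-1$ degrees of freedom. Here $\nu-d\ge2d\arccosh(1+\epsilon_0)$ and $t\le\delta n$. So with high probability
\begin{equation}\label{eq:rateI}
|\Pi z_t|^2\le(1+\eta)(\nu-d)\qquad\text{for all }t\le N .
\end{equation}

Model II needs two lemmas. The first bounds the total progress sharply.

\begin{lemma}\label{lem:total}
In Model II, $\sum_{t\le N}|\Pi z_t|^2\le2N\sqrt{\mu d}+O(n\sqrt L)$ with high probability.
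\end{lemma}

\begin{proof}
By \eqref{eq:telescope} the sum equals $\tr Z-\tr Z_N$. Since $\Phi_N$ is empty, Lemma \ref{lem:post} shows that $\tr Z_N$ is chi-square with $K_0=(d-N)(d-N+1)$ degrees of freedom, whatever the algorithm does.

To bound $\tr Z$ we use the integration by parts known as a loop equation (see, e.g., \cite{Joh}). The eigenvalues $x_1,\ldots,x_d$ of $Z$ have density proportional to $\prod_{i<j}|x_i-x_j|\prod_i(\mu+x_i)^{-N}e^{-x_i/2}$. For a rational function $\phi$ with $\phi(0)=0$ and no pole in $[0,\infty)$,
\[
\E\sum_{i\le j}\frac{\phi(x_i)-\phi(x_j)}{x_i-x_j}=\E\sum_i\phi(x_i)\Bigl(\frac N{\mu+x_i}+\frac12\Bigr),
\]
where the terms with $i=j$ are read as $\phi'(x_i)$. Take $\phi(x)=x(x+\mu)/(x+\mu+\omega)$ with $\omega=N\sqrt{\mu/d}\le N$. Put $r_i=(\mu+\omega)/(x_i+\mu+\omega)$ and $\bar r=\sum_ir_i$, so that $\phi(x_i)=x_i-\omega(1-r_i)$. The identity becomes
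\[
\E\tr Z=d(d+1)-2Nd+\omega d+\E\Bigl[(2N-\omega)\bar r-\frac\omega{\mu+\omega}\Bigl(\bar r^2+\sum_ir_i^2\Bigr)\Bigr].
\]
Drop $\sum_ir_i^2$ and maximize over $\bar r$. The bracket is at most $N^2(1+\mu/\omega)$, whence
\begin{equation}\label{eq:mean}
\E\tr Z\le K_1:=K_0+N+2N\sqrt{\mu d}.
\end{equation}

Now tilt the law of $Z$ by $e^{\theta\tr Z/2}$ with $0\le\theta<1$. Under the tilted law, $(1-\theta)Z$ has the density \eqref{eq:prior} with $(1-\theta)\mu$ in place of $\mu$. By \eqref{eq:mean}, the tilted mean of $\tr Z$ is at most $K_1/(1-\theta)$. Integrating in $\theta$ gives $\E e^{\theta\tr Z/2}\le(1-\theta)^{-K_1/2}$. Since $K_1=O(n^2)$, Chernoff's bound shows that $\tr Z\le K_1+O(n\sqrt L)$ and $\tr Z_N\ge K_0-O(n\sqrt L)$ with probability at least $1-2e^{-L}$.
\end{proof}

The second lemma shows that no single query makes much progress. The direction of $z_t$ is not known before the query in Model II, and the lemma supplies a substitute lying in a subspace fixed in advance.

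\begin{lemma}\label{lem:single}
In Model II let $\cS_t=\spn(v,V,Y,\Phi_{t-1})$, which has dimension at most $2N+1$. With high probability, for every $t\le N$ there is $s_t\in\cS_t$ such that
\[
U^*s_t=U^*z_t\qquad\text{and}\qquad|\Pi z_t|^2\le|\Pi s_t|^2\le\eta n_0 .
\]
\end{lemma}

\begin{proof}
Condition on $(\cF_{t-1},\Phi_{t-1},U)$. By Lemma \ref{lem:post}, $Z_{t-1}=\Lambda Z'\Lambda$, where $\Lambda=(I+\Phi_{t-1}\Phi_{t-1}^*)^{-1/2}$ and $Z'$ is Wishart on $(Y,U)^\perp$ with identity covariance. Let $\bar y$ be the projection of $y$ on $Y^\perp$, and put $y'=\Lambda\bar y$ and $s'=(Z'+\mu I)y'$.

By \eqref{eq:update} and $D_{t-1}Y=0$, the vector $w+\mu\bar y=v-(D_{t-1}-\mu I)\bar y$ lies in $\spn(v,V,Y)$. By \eqref{eq:telescope}, $\Pi(w+\mu\bar y)=\Lambda Z'y'+\mu\bar y$. This differs from $s'$ by an element of $\spn(\Phi_{t-1})\subset U^\perp$, since that span contains the range of $\Lambda-I$. Hence there is $s\in\cS_t$ with $\Pi s=s'$ and $U^*s=U^*w$.

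In particular $s'$ lies in $\Pi\cS_t\cap Y^\perp$, a subspace that is fixed by our conditioning. Lemma \ref{lem:edge} gives, outside an event of probability $e^{-\delta_0n}$,
\[
y^*w=y'^*Z'y'=s'^*Z'(Z'+\mu I)^{-2}s'\ge\frac{|s'|^2}{\eta n_0}.
\]
Also $|\Pi w|=|\Lambda Z'y'|\le|Z'y'|\le|s'|$. Take $s_t=s/\sqrt{y^*w}$, and use a union bound over $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:lower}

Put $\Delta=kL^2$ and $\Delta'=\eta^3n_0/4$, so that $\Delta\le\Delta'$ for small $\delta$. Define
\[
B_t=U^*H_tU+\Delta I,\qquad B_t'=U^*H_tU+\Delta'I,\qquad\xi_t=U^*z_t .
\]
Then $B_0=\Delta I$ and $B_t=B_{t-1}+\xi_t\xi_t^*$. By Lemma \ref{lem:post}, the overlap lemma applies conditionally on $(\cF_t,\Phi_t)$ to any subspace determined by these data. We use it with $B_t$ for lines, and with $B_t'$ for subspaces of dimension at most $3\delta n$. There will be at most $2N+1\le n$ applications. Since $\log n\le k+L$, we have $ne^{-\Delta/4}\to0$, so with high probability \eqref{eq:overlap} holds in all of them. We work on this event and on the events of Section \ref{sec:step}.

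\paragraph{Some direction of the kernel stays hidden.}
We show by induction that
\begin{equation}\label{eq:hidden}
\lmin(B_t)\le\Delta'\qquad\text{for all }t\le N .
\end{equation}
This is true for $t=0$. Suppose it is true at all times before $t$, and let $1\le i\le t$.

In Model I, apply \eqref{eq:overlap} at time $i-1$ to the line through the $i$th query, which contains $z_i$. With \eqref{eq:rateI} and the concavity of the logarithm,
\[
\log\frac{\det B_i}{\det B_{i-1}}=\log(1+\xi_i^*B_{i-1}^{-1}\xi_i)\le\log\Bigl(1+\frac{(1+\eta)(\nu-d)}{(1-3\eta)n_0}\Bigr)\le(1+O(\eta))\log\frac\nu d .
\]
Here $\log(\nu/d)=(1+O(\eta))\,2\alpha$.

In Model II, first apply \eqref{eq:overlap} at time $i-1$ with $B_{i-1}'$ and $\cS_i$. This is allowed because $\lmin(B'_{i-1})\le2\Delta'$. By Lemma \ref{lem:single}, $\xi_i^*(B_{i-1}')^{-1}\xi_i\le\eta/(1-3\eta)\le1$. Hence $B_i\preceq2B_{i-1}'$, and $\lmin(B_i)\le4\Delta'=\eta^3n_0$. We may therefore apply \eqref{eq:overlap} again, now at time $i$, with $B_i$ and the line through $z_i$. As $|\Pi z_i|^2\le\eta n_0$, it gives
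\[
\log\frac{\det B_i}{\det B_{i-1}}=-\log(1-\xi_i^*B_i^{-1}\xi_i)\le(1+O(\eta))\frac{|\Pi z_i|^2}{n_0}.
\]
Lemma \ref{lem:total} bounds the sum of these terms, and $2\sqrt{\mu d}/n_0=(1+O(\eta))\,2\alpha$ because $\alpha=(1+O(\epsilon))\sqrt{2\epsilon}$.

In both models, since $2\alpha N\le(1-\gamma)kL$,
\[
\log\det B_t-k\log\Delta\le(1+O(\eta))\,2\alpha N+O(\sqrt L)\le(1-\gamma/2)\,kL .
\]
It follows that $\lmin(B_t)\le\Delta e^{(1-\gamma/2)L}=nL^2e^{-\gamma L/2}$. For small $\delta$ this is at most $\Delta'$, which proves \eqref{eq:hidden}.

\paragraph{The output misses that direction.}
Let $\hat A$ be the output, of rank at most $\delta n$, restricted to its first $n$ rows. Let $Y$ refer to time $N$, and let $\cS$ be the projection of the range of $\hat A$ on $Y^\perp$. Put $u=Ue$, where $e$ is a unit eigenvector of $B_N'$ for $\lmin(B_N')\le2\Delta'$. By \eqref{eq:overlap},
\[
(u^*s)^2\le2\Delta'\,|(B_N')^{-1/2}U^*s|^2\le\eta^3|\Pi s|^2\qquad(s\in\cS).
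\]
Given $(\cF_N,U)$, the operator $Z_N$ is Wishart with identity covariance and at least $\rho_+/10$ degrees of freedom, in either model. The subspace $\Pi\cS\subset(Y,U)^\perp$ is fixed and has dimension at most $\delta n$. By Lemma \ref{lem:gauss} and the monotonicity of Schur complements, with high probability
\[
s^*R_Ns\ge s^*Z_Ns\ge\frac{\rho_+}{20}\,|\Pi s|^2\qquad(s\in\cS).
\]
So $\Pi s\mapsto u^*s$ is a well-defined linear functional on $\Pi\cS$, of squared norm at most $20\eta^3/\rho_+$ for the inner product given by $R_N$. Let $b\in\Pi\cS$ represent it, and put $x=u-R_Nb$.

The vector $x$ is orthogonal to $Y$ and to $\cS$, and hence to the range of $\hat A$. Also $|x|\ge1$, because $R_Nb\perp u$. Since $Mu=0$ and $R_N^{-1}$ is the compression of $M$ to $(Y,U)^\perp$,
\[
x^*Mx=b^*R_Nb\le\frac{20\eta^3}{\rho_+}\le\frac{\eta}{2\rho_+}.
\]
From \eqref{eq:input} we conclude that
\[
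\|A-\hat A\|\ge\frac{x^*Ax}{|x|^2}\ge\lambda-\frac\eta2(\lambda-1)\ge1+\Bigl(1-\frac\eta2\Bigr)(1+\eta)\epsilon>1+\epsilon .
\]
By \eqref{eq:tail}, the algorithm violates \eqref{eq:goal} with high probability. Together with \eqref{eq:upper}, this proves part (ii).

\paragraph{The whole range.}
We always have $k\le\MV\le n$. Indeed, $n$ products reveal $A$. In the other direction take $A=XX^*$ with $X$ an $n\times k$ Gaussian matrix, as in \cite{Zh}. Then \eqref{eq:goal} forces $\hat A=A$, but after fewer than $k$ queries the conditional law of $A$ has no atoms, by Lemma \ref{lem:adaptive}.

Let $\delta$ correspond to $\gamma=1/4$. If $k>\delta n$, these two bounds already give part (i). If $k\le\delta n$, the upper bound follows from \eqref{eq:upper}, and the lower bound follows from part (ii) as long as $N_\star\le\delta n$. If $N_\star>\delta n$, increase $\epsilon$ until $N_\star=\delta n$. This can only decrease $\MV$, so $\MV\ge3\delta n/4$. \qed

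\section{Discussion}

The variable $W$ of Witten and Cand\`es determines the worst case of the power scheme exactly and bounds that of the Krylov scheme. To first order, the number of products suggested by the Krylov bound is also the cost of the problem itself. Adaptive block sizes, restarts and outputs of higher rank cannot reduce it by a fixed fraction in the regime of Theorem \ref{thm:main}(ii), apart from the additive term $O(k)$.

Some finer questions remain. When $N_\star$ is comparable to $n$, we determine $\MV$ only up to a constant factor. We do not know whether $\MV=(1+o(1))\min\{n,N_\star\}$ there; our auxiliary matrix uses up to $2N$ dimensions, which are no longer negligible. We have not optimized the term $O(k)$, which matters only when $1+\epsilon$ is at least a fixed power of $n/k$. Finally, the extremal matrix in \eqref{eq:power} depends on $\theta$, so that identity gives an upper bound on the worst-case \emph{expected} error but not its exact value.

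\appendix
\section{Appendix}

A Wishart matrix $Z$ of dimension $d$ with $\nu\ge d$ degrees of freedom and covariance $\Gamma$ has density proportional to $\det(Z)^{(\nu-d-1)/2}\exp(-\frac12\tr\Gamma^{-1}Z)$. If $\Gamma=I$, then $\tr Z\sim\chi^2_{d\nu}$, and $|x|^2/(x^*Z^{-1}x)\sim\chi^2_{\nu-d+1}$ for fixed $x\ne0$; see \cite[Chapter 3]{Mui}.

The first bound below is in \cite{DS}. The second comes from \cite{CD}, see \cite[Proposition A.3]{HMT}; it is immediate for $k=\ell=1$.

\begin{lemma}\label{lem:gauss}
Let $G$ be an $\ell\times k$ Gaussian matrix with $\ell=k+p\ge k$. With probability at least $1-2e^{-x^2/2}$, its singular values lie within $\sqrt k+x$ of $\sqrt\ell$. If $k\ge2$ or $p=0$, then also $\P\bigl(\|G^\dagger\|\ge x\,e\sqrt\ell/(p+1)\bigr)\le x^{-(p+1)}$ for $x\ge1$.
\end{lemma}

The next lemma is proved for square $X$ in \cite{BHSW} and for rectangular $X$ in \cite{Zh}.

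\begin{lemma}\label{lem:adaptive}
Let $M=XX^*$, where $X$ is an $n\times d$ Gaussian matrix and $d\le n$. Let $V$ hold $t<d$ linearly independent queries chosen adaptively, and let $Y=MV$. Given $(V,Y)$, the matrix $M-Y(Y^*V)^{-1}Y^*$ is distributed as $X'X'^*$, where $X'$ has $d-t$ independent standard Gaussian columns in $V^\perp$.
\end{lemma}

\begin{proof}
Let $v$ be the first query and $g=X^*v/|X^*v|$. Then $Mv=|X^*v|\,Xg$ and $M-Mvv^*M/(v^*Mv)=X(I-gg^*)X^*$. Given $X^*v$ and $Xg$, the restriction of $X$ to $g^\perp$ is a standard Gaussian map into $v^\perp$. A later query to $M$ is equivalent to a query to this remainder, so we conclude by induction.
\end{proof}

The last estimate is used in Lemma \ref{lem:single}.

\begin{lemma}\label{lem:edge}
For each $\eta\in(0,1)$ there is $\delta_0>0$ such that the following holds for all large $n$. Let $Z$ be Wishart of dimension $d'\in[n/2,n]$, with $d'+1$ degrees of freedom and identity covariance. Let $0<\mu\le\delta_0n$, and let $\cS$ be a fixed subspace of dimension at most $\delta_0n$. With probability at least $1-e^{-\delta_0n}$,
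\[
s^*Z(Z+\mu I)^{-2}s\ge\frac{2|s|^2}{\eta n}\qquad\text{for all }s\in\cS .
\]
\end{lemma}

\begin{proof}
Put $\zeta=\eta/160$. The Marchenko--Pastur density $\frac1{2\pi}\sqrt{(4-x)/x}$ gives mass more than $\zeta/4$ to $[\zeta^2,2\zeta^2]$. Averages of Lipschitz functions of the singular values of a normalized Gaussian matrix concentrate exponentially \cite{GZ}. So, except with exponentially small probability, $Z$ has at least $\zeta d'/5$ eigenvalues in $[\zeta^2d',2\zeta^2d']$. On that interval $x/(x+\mu)^2\ge1/(8\zeta^2n)$, provided that $\delta_0\le\zeta^2/2$.

The corresponding spectral projector $P$ is uniformly distributed given its rank. Equivalently, we may fix $P$ and take $\cS$ to be the range of a Gaussian matrix $G$. Applying Lemma \ref{lem:gauss} to $G$ and $PG$ shows that, for small $\delta_0$, we have $|Ps|^2\ge\zeta|s|^2/10$ on $\cS$, except with exponentially small probability. The product of the two bounds is $|s|^2/(80\zeta n)=2|s|^2/(\eta n)$.
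\end{proof}

\end{document}
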